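# The topological classification of almost zero-dimensional Polish groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost zero-dimensional Polish group of positive dimension is homeomorphic to complete Erdős space $\mathfrak E_c$ or to its countable power $\mathfrak E_c^\omega$. A local criterion decides which. Consequently, the homeomorphism groups of the Sierpiński carpet, the universal Menger continua and the Lelek fan are homeomorphic to $\mathfrak E_c^\omega$. We also determine the topological types of analytic P-ideals, and show that the hyperspace of compact subsets of $\mathfrak E_c$ is homeomorphic to $\mathfrak E_c^\omega$.

## 1. Introduction

All spaces are separable and metrizable, and $\approx$ means "is homeomorphic to". A *C-set* is an intersection of clopen sets. A space is *almost zero-dimensional* (AZD) if every point has a neighbourhood base of C-sets. Such spaces have dimension at most one [OT]. The basic Polish example of dimension one is
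$$\mathfrak E_c=\{x\in\ell^2: x_i\in\{0,1,\tfrac12,\tfrac13,\dots\}\text{ for all }i\}.$$

### Previous results

The space $\mathfrak E_c$ was characterized by Kawamura, Oversteegen and Tymchatyn [KOT] and by Dijkstra and van Mill [DM1]. Dijkstra, van Mill and Steprāns [DMS] proved that $\mathfrak E_c^\omega\not\approx\mathfrak E_c$, and Dijkstra [D2] characterized $\mathfrak E_c^\omega$.

Hernández-Gutiérrez and Zaragoza [HZ] characterized $\mathbb Q\times\mathfrak E_c$ and identified it with the hyperspace of finite subsets of $\mathfrak E_c$. Lipham [L] answered their question on $\sigma$-products. They also record Zaragoza's question [Z] of whether the hyperspace $\mathcal K(\mathfrak E_c)$ of nonempty compact sets is homeomorphic to $\mathfrak E_c$ or to $\mathfrak E_c^\omega$.

Much of this theory was motivated by topological groups, and some special classes have been classified. Nondiscrete, weakly closed, line-free subgroups of separable reflexive Banach spaces are homeomorphic to $\mathfrak E_c$ [DGK]. So are the Polishable $F_\sigma$ ideals that are not locally compact [DM1].

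The central examples are the homeomorphism groups of the Sierpiński carpet and of the universal Menger continua $\mu^n$, $n\ge1$. These groups are AZD [OT]. They are not zero-dimensional, as stated by Brechner [Br] and proved by Dijkstra [D1]. They are not homeomorphic to $\mathfrak E_c$ [DMS]. To my knowledge, their topological type has remained undetermined.

### New results

Give a Polish group $G$ a compatible left-invariant metric. A nonempty set $A\subset G$ is *$\delta$-cohesive* if every nonempty relatively clopen subset of $A$ has diameter at least $\delta$. It is *uniformly cohesive* if this holds for some $\delta>0$. Every subgroup of positive dimension is uniformly cohesive, since otherwise the translates of its small clopen subsets would form a base.

**Theorem A.** *Let $G$ be an AZD Polish group of positive dimension.*

1. *If some neighbourhood of the identity contains no uniformly cohesive set, then $G\approx\mathfrak E_c$.*
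2. *Otherwise $G\approx\mathfrak E_c^\omega$. In particular, this holds if $G$ has arbitrarily small subgroups of positive dimension.*

Combining this with the classical zero-dimensional characterizations [Ke, §7], every infinite AZD Polish group is homeomorphic to exactly one of
$$\mathbb N,\qquad 2^\omega,\qquad \mathbb N\times2^\omega,\qquad \mathbb N^\omega,\qquad \mathfrak E_c,\qquad \mathfrak E_c^\omega .$$

**Corollary B.** *The homeomorphism groups of the Sierpiński carpet, of every $\mu^n$ with $n\geq1$, and of the Lelek fan are homeomorphic to $\mathfrak E_c^\omega$.*

**Corollary C.** *Every analytic P-ideal on $\mathbb N$ containing the finite sets is, in its Polish group topology, homeomorphic to one of the six spaces above.*

The same method answers Zaragoza's question.

**Theorem D.** $\mathcal K(\mathfrak E_c)\approx\mathfrak E_c^\omega$.

The dividing line in Theorem A is suggested by [DMS], where $\mathfrak E_c$ and $\mathfrak E_c^\omega$ are distinguished by their small closed subsets. We construct the homeomorphisms directly and do not use the characterization in [D2].

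## 2. Preliminaries

Throughout Sections 2–6, $G$ is an AZD Polish group. Let $\|x\|\le1$ be the distance from $x$ to the identity $1$ in a compatible left-invariant metric. Put
$$d_L(x,y)=\|x^{-1}y\|,\quad d_R(x,y)=\|xy^{-1}\|,\quad \rho=d_L+d_R,\quad V_\gamma=\{x:\|x\|\le\gamma\}.$$
The metric $\rho$ is complete [BeK, §1.2]. For fixed $v$, the function $a\mapsto\|ava^{-1}\|$ is 2-Lipschitz for $d_R$. It follows that a product of two $d_R$-Cauchy sequences is $d_R$-Cauchy.

### C-sets

By the Lindelöf property, every C-set is the intersection of a decreasing sequence of clopen sets, and two disjoint C-sets can be separated by a clopen set. The next lemma is essentially a special case of a theorem of Dijkstra and Lipham [DL].

**Lemma 1.** *Let $Y\subset X$. If every point of $X$ has a C-set neighbourhood $B$ such that $B\cap Y$ is a C-set, then $Y$ is a C-set. In particular, in an AZD space, relatively clopen subsets of C-sets are C-sets.*

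*Proof.* Choose such sets $B_1,B_2,\dots$ whose interiors cover $X$. Fix $x\notin Y$, and put $B^i=\{x\}\cup B_1\cup\dots\cup B_i$ and $P_0=X$. Suppose $P_i$ is clopen and $P_i\cap B^i\cap Y=\emptyset$. Choose a clopen $O\supset P_i\cap B^i$ missing $Y\cap B_{i+1}$, and put $P_{i+1}=P_i\cap O$. Then $P=\bigcap_iP_i$ agrees with $P_i$ on $B^i$. So $P$ is clopen, contains $x$ and misses $Y$. ∎

Call $S\subset G$ *$\varepsilon$-scattered* if for every nonempty $S'\subset S$ there is a clopen $O\subset G$ such that $S'\cap O$ is nonempty and lies in a C-set of $\rho$-diameter at most $\varepsilon$.

**Lemma 2.** (a) *Finite unions of $\varepsilon$-scattered sets are $\varepsilon$-scattered.*

(b) *Let $S$ be $\varepsilon$-scattered. There are clopen sets $O_S(p)\ni p$ for $p\in S$, only countably many of them distinct, such that every sequence in $S$ with $p_{n+1}\in O_S(p_n)$ for all $n$ has a tail of $\rho$-diameter at most $\varepsilon$.*

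*Proof.* (a) Let $\emptyset\neq S'\subset S_1\cup S_2$. If some clopen set meets $S'$ but not $S'\cap S_1$, use the property of $S_2$. Otherwise choose a clopen $O$ and a C-set $B$ of diameter at most $\varepsilon$ with $\emptyset\ne S'\cap S_1\cap O\subset B$. Since $O\setminus B$ is a union of clopen sets missing $S'\cap S_1$, we get $S'\cap O\subset B$.

(b) Exhaust $S$ by a transfinite sequence of clopen sets $O_\xi$ such that each $S\cap O_\xi\setminus\bigcup_{\zeta<\xi}O_\zeta$ is nonempty and has diameter at most $\varepsilon$. This sequence is countable. Let $O_S(p)$ be its first term containing $p$. The indices of the points $p_n$ are nonincreasing, hence eventually constant. ∎

### Gauges

Given clopen sets $O_1,O_2,\dots$, let $\mathcal W$ be the topology generated by them and their complements. A set is *$n$-fine* if it is contained in or disjoint from each of $O_1,\dots,O_n$. The following is a version of the representation of AZD spaces as graphs of semicontinuous functions [DM2, Chapter 4].

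**Lemma 3.** *One can choose $(O_n)$ so that for every $\theta>0$ there is a continuous, $\mathcal W$-lower semicontinuous $g:G\to[0,\infty)$, called a* gauge of mesh $\theta$, *with these properties.*

- **(G1)** *There is a C-set $B\subset V_\theta$ such that each set $\{g\le M\}$ is covered by finitely many left translates of $B$.*
- **(G2)** *For some $s>0$, $g$ is bounded on every left translate of $V_s$.*
- **(G3)** *For all $x$ and $\varepsilon>0$ there are $n$ and $\delta>0$ such that $\rho(x,y)<\varepsilon$ whenever $\{x,y\}$ is $n$-fine and $g(y)\le g(x)+\delta$.*
- **(G4)** *If $A$ is $\delta$-cohesive and $\delta>2\theta$, then $g$ is unbounded on every nonempty relatively clopen subset of $A$.*

*Proof.* Put $\nu(x)=\sup_U\inf_{u\in U}\|u\|$, where $U$ ranges over the clopen neighbourhoods of $x$. Then $\nu(x)\le\|x\|$ and $\nu(xv)\le\nu(x)+\|v\|$, and the sublevel sets of $\nu$ are C-sets. Since $G$ is AZD, the sets $\{\nu\le s\}$ with $s>0$ form a neighbourhood base at $1$.

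Let $(q_i)$ be dense in $G$ and put $\nu_i(x)=\nu(q_i^{-1}x)$. By the Lindelöf property, we can choose $(O_n)$ so that every $\nu_i$ is $\mathcal W$-lower semicontinuous. Take $s>0$ with $B=\{\nu\le3s\}\subset V_\theta$, and define
$$g=\sum_i2^{-i}\nu_i+\sum_n\Big(\min_{i\le n}\nu_i-2s\Big)^+ .$$
If $q_i\in xV_s$, the terms of the second sum with $n\ge i$ vanish on $xV_s$. This gives continuity and (G2). If $g(x)\le M$ and $n>M/s$, then $\min_{i\le n}\nu_i(x)\le3s$. This gives (G1).

Suppose $x_l\to x$ in $\mathcal W$ and $\limsup g(x_l)\le g(x)$. All summands are lower semicontinuous, so $\nu_i(x_l)\to\nu_i(x)$ for each $i$. Taking $q_i$ close to $x$ shows that $x_l\to x$. This gives (G3).

Finally, a nonempty set covered by finitely many C-sets has a nonempty relatively clopen subset inside one of them, as one sees from a minimal subcover. So (G1) implies (G4). ∎

We fix $(O_n)$ from now on. By (G3), these sets separate points. Hence:

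**(LF)** If $U^r\cup\{y\}$ is $r$-fine for $r=1,2,\dots$, and a continuous function $f$ satisfies $f\ge f(y)+c$ on $\bigcup_r U^r$ for some $c>0$, then the family $(U^r)$ is locally finite.

### Nests

Fix a gauge $g$. A *nest* is a finite or infinite sequence $(U_m,y_m)_{m\ge0}$, starting with $(G,1)$, in which the $U_m$ are decreasing clopen sets and $y_m\in U_m$. For $m\ge1$ we require that $U_m$ be $m$-fine and that $g\ge g(y_m)-2^{-m}$ on $U_m$.

In a *tree of nests*, each node carries a finite nest, and the root carries $(G,1)$. The nests of the children of a node properly extend its nest, and their last sets partition its last set. An infinite branch is *convergent* if its sequence $(y_m)$ converges.

**Lemma 4.** (a) *If the points $y_m$ of an infinite nest have a cluster point $x$, then $y_m\to x$ and $\bigcap U_m=\{x\}$. In a tree of nests, taking limits is a bijection from the convergent branches onto $G$.*

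(b) *Let $x^l\to x$. Then the branch of $x^l$ agrees with that of $x$ on longer and longer initial segments. Moreover, for each $\varepsilon>0$ there is $N$ such that $\rho(y^l_m,x)<\varepsilon$ for all sufficiently large $l$ and all $m\ge N$.*

*Proof.* A cluster point lies in every $U_m$. If $x\in\bigcap U_m$, then $g(y_m)\le g(x)+2^{-m}$, so $y_m\to x$ by (G3). This proves (a). For (b), we have $x^l\in U_N$ for large $l$, and $g(y_m^l)\le g(x^l)+2^{-m}$. Apply (G3) again. ∎

### Labelled trees

Let $\kappa\in\{1,\omega\}$. A *labelled tree of width $\kappa$* is a countable rooted tree $\mathcal T$ such that:

- each node of depth $n\ge1$ has a label $\lambda\in[0,\infty)^{\min(n,\kappa)}$;
- each node has infinitely many children with any given rational label of the appropriate length.

For a branch $b$, let $S_k^n(b)$ be the sum of the coordinates $\lambda(k)$ of its labels at depths greater than $n$. Missing coordinates count as $0$. Call $b$ *summable* if all these sums are finite.

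Let $\Sigma(\mathcal T)$ be the space of summable branches, with the topology generated by the nodes and the functions $S^0_k$. Thus $b^l\to b$ if and only if $b^l$ agrees with $b$ on longer and longer initial segments and
$$\lim_n\limsup_l S_k^n(b^l)=0\quad\text{for every }k.$$

Put $\Lambda=\mathbb Q_{\ge0}\times\mathbb N$, and give the letter $(t,i)$ the weight $|(t,i)|=t$. The finite strings over $\Lambda$, labelled by the weight of their last letter, form a labelled tree of width 1. Its space of summable branches is
$$\mathbb M=\Big\{x\in\Lambda^{\mathbb N}:\sum_n|x_n|<\infty\Big\}.$$

**Lemma 5.** *If $\mathcal T$ has width $\kappa$, then $\Sigma(\mathcal T)\approx\mathbb M^\kappa$.*

*Proof.* Replace each irrational label coordinate at depth $n$ by a nonnegative rational within $2^{-n}$. This does not change $\Sigma(\mathcal T)$. The children of each node of depth $n-1$ are now in label-preserving bijection with $\Lambda^{\min(n,\kappa)}$. The $k$-th coordinates at depths $k,k+1,\dots$ give the $k$-th factor. ∎

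## 3. Proof of Theorem A(1)

**Proposition 6.** *If $\dim G>0$ and some $V_\theta$ contains no uniformly cohesive set, then $G\approx\mathbb M$.*

*Proof.* The group $G$ is uniformly cohesive. Shrink $\theta$ so that (G4) applies to $A=G$, and let $g$ be a gauge of mesh $\theta$. Put $L_M=\{g\le M\}$ for $M\in\mathbb N$.

*Step 1: $L_M$ is $\varepsilon$-scattered for every $\varepsilon>0$.* Translations are $\rho$-uniformly continuous. So by Lemma 2(a) it suffices to treat the set $B$ of (G1).

Let $\emptyset\ne S'\subset B$, and let $Q\subset B$ be the smallest C-set containing $S'$. By hypothesis, $Q$ has a nonempty relatively clopen subset $P$ of $d_L$-diameter at most $\varepsilon/2$. Applying the hypothesis to $P^{-1}$, we may shrink $P$ so that its $d_R$-diameter is also at most $\varepsilon/2$. By Lemma 1, $P$ and $Q\setminus P$ are C-sets, so $P=Q\cap O$ for some clopen $O$. By the minimality of $Q$, the set $O$ meets $S'$, as required.

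*Step 2: complete metrics.* Apply Lemma 2(b) to every $L_M$ with every $\varepsilon=2^{-k}$. Adjoin the resulting clopen sets and their complements to $\mathcal W$. This gives a separable metrizable topology $\mathcal W'$.

The second player wins the strong Choquet game on $(L_M,\mathcal W')$ as follows. She answers the point $p_n$ with a $\mathcal W'$-clopen neighbourhood contained in the sets $O_{L_M}(p_n)$ for $\varepsilon=2^{-1},\dots,2^{-n}$. Then $(p_n)$ is $\rho$-Cauchy, and its limit lies in all her answers. Hence $(L_M,\mathcal W')$ has a complete compatible metric $\rho_M$ [Ke, 8.17].

Call a $\mathcal W'$-clopen set *$n$-small* if it is $n$-fine and its trace on $L_M$ has $\rho_M$-diameter at most $2^{-n}$ for each $M\le n$. The $n$-small sets cover $G$.

*Step 3: the tree.* We build a tree of nests in which each node adds one term, whose set is $\mathcal W'$-closed. Let $(U,y)$ be the last term at a node of depth $n-1$. List the nonnegative rationals as $t_1,t_2,\dots$, each infinitely often.

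Recursively, choose an $n$-small, $r$-fine set $P_r\ni y$ missing $U^1,\dots,U^{r-1}$. There is $y^r\in U\cap P_r$ with
$$g(y^r)=g(y)+t_r+2^{-n}.$$
Otherwise the part of $U\cap P_r$ where $g$ is below this value would be clopen, contradicting (G4). Let $U^r$ be the intersection of $U\cap P_r$ with a $\mathcal W'$-clopen neighbourhood of $y^r$ on which $g\ge g(y^r)-2^{-n-1}$. Give the child $(U^r,y^r)$ the label $t_r$.

By (LF), $U\setminus\bigcup_r U^r$ is clopen. It is also $\mathcal W'$-closed. Partition it into its nonempty traces on countably many disjoint $n$-small sets. In each piece choose a point $y'$ minimizing $g$ to within $2^{-n}$, and give this child the label $(g(y')-g(y))^+$.

*Step 4: the homeomorphism.* At depth $n\ge2$, the label differs from $g(y_n)-g(y_{n-1})$ by at most $2^{1-n}$. So a branch is summable exactly when $(y_n)$ stays in some $L_M$. In that case $(y_n)$ is $\rho_M$-Cauchy, and its $\mathcal W'$-limit lies in $\bigcap U_n$. Thus the summable branches are exactly the convergent ones.

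For the branch $b$ of a point $x$ and $n\ge1$, we have
$$\big|S_1^n(b)-(g(x)-g(y_n))\big|\le2^{1-n}.$$
By the continuity of $g$ and (G3), the bijection $G\to\Sigma(\mathcal T)$ is a homeomorphism. Lemma 5 finishes the proof. ∎

Sections 4–6 prove the following counterpart.

**Proposition 7.** *If every neighbourhood of $1$ contains a uniformly cohesive set, then $G\approx\mathbb M^\omega$.*

*Proof of Theorem A from Propositions 6 and 7.* The summable ideal
$$\mathcal I=\Big\{a\subset\mathbb N:\sum_{i\in a}1/i<\infty\Big\},$$
with the metric $\sum_{i\in a\triangle b}1/i$, is a Polish group homeomorphic to $\mathfrak E_c$ [DM1]. It cannot be homeomorphic to $\mathbb M^\omega$, because $\mathfrak E_c\not\approx\mathfrak E_c^\omega$ [DMS]. The two propositions therefore give $\mathbb M\approx\mathfrak E_c$, and Theorem A follows. ∎

## 4. Moving inside a cohesive set

Fix a gauge $h$. A set $F\subset G$ is a *track* (for $h$) if $h$ is unbounded on every nonempty relatively clopen subset of $F$. Unions of tracks are tracks, and so are relatively clopen subsets of tracks.

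**Lemma 8.** *Let $F$ be a track and let $M,\varepsilon>0$. Every $p\in F$ lies in a track $F'\subset F$ such that $F'\cap\{h\le M\}$ is $\varepsilon$-scattered.*

*Proof.* Call a set *thin* if its intersection with $\{h\le M\}$ is $\varepsilon$-scattered. Let $Y$ be the union of all thin tracks in $F$. Since $\{h>M\}$ is a union of clopen sets, $F\setminus Y\subset\{h\le M\}$.

It suffices to show that $Y$ is a C-set of $F$. Then $F\setminus Y$ is a union of relatively clopen sets on which $h$ is bounded, so it is empty. By Lemma 1, we need only show that $Y\cap B$ is a C-set of $F$ whenever $B$ is a C-set of $G$ that meets $Y$ and has $\rho$-diameter at most $\varepsilon$.

Write $B=\bigcap P_i$ with $P_i$ clopen and decreasing. Choose a dense sequence $(p_i)$ in $Y\cap B$ and thin tracks $F_i\subset F$ with $p_i\in F_i$. Put $S=\bigcup_i(F_i\cap P_i)$, which is a track. Let $Q\subset B$ be the smallest C-set of $F$ containing $Y\cap B$.

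*The set $S\cup Q$ is thin.* A nonempty subset of it either lies in $B$ or has a nonempty part outside some $P_i$. That part lies in $F_1\cup\dots\cup F_{i-1}$, which is thin by Lemma 2(a).

*The set $S\cup Q$ is a track.* Suppose $h$ is bounded on a relatively clopen subset $P$. Then $P$ misses $S$, so $P$ is a relatively clopen subset of $Q$ missing every $p_i$. Hence $P$ misses $Y\cap B$. By Lemma 1, $Q\setminus P$ is a C-set of $F$. The minimality of $Q$ gives $P=\emptyset$.

It follows that $Q\subset Y$, so $Y\cap B=Q$. ∎

**Lemma 9.** *Let $A$ be a track and $p_0\in A$. One can recursively define* plays $\pi=(p_0,\dots,p_n)$ *and tracks $F(\pi)$ with $p_n\in F(\pi)\subset A$ so that:*

- *$(p_0)$ is a play, and the one-term extensions of a play $\pi$ are obtained by appending any point of $F(\pi)$;*
- *every infinite play on which $h$ is bounded converges in $G$.*

*Proof.* Put $F(p_0)=A$. Given $p_n\in F(p_0,\dots,p_{n-1})$, use Lemma 8 to choose a track $F_n'\subset F(p_0,\dots,p_{n-1})$ containing $p_n$ such that $S_n=F'_n\cap\{h\le n\}$ is $2^{-n}$-scattered. Define
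$$F(p_0,\dots,p_n)=F_n'\cap\bigcap\{O_{S_i}(p_n):1\le i\le n,\ p_n\in S_i\}.$$
Suppose $h(p_n)\le M$ for all $n$, and let $i\ge M$. Then $p_n\in S_i$ and $p_{n+1}\in O_{S_i}(p_n)$ for all $n\ge i$. By Lemma 2(b), $(p_n)$ is $\rho$-Cauchy. ∎

## 5. Proof of Proposition 7: the construction

We build a labelled tree of nests of width $\omega$. The idea is as follows.

Children with prescribed labels are produced by *steering* the point $y$ along small cohesive sets. The rest of the parent's set must also be divided among children. We have no control over the *free* steps leading to those children, and we label them afterwards.

We maintain a factorization $y=zw$, in which $w$ records the steering and $z$ absorbs the free steps. The main difficulty is that free steps may cancel the steering, so that $y$ converges while $z$ and $w$ diverge. We prevent this by returning $w$ to earlier values, in the manner of a finite-injury priority argument.

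### 5.1 Channels

Put $\eta_1=1/4$. Given $\eta_j$, choose in turn:

- a uniformly cohesive $A_j$ with $1\in A_j\subset V_{\eta_j}$, obtained by translating a sufficiently small one;
- a gauge $h_j$ for which $A_j$ is a track, and a number $s$ as in (G2) for $h_j$;
- a gauge $g_j$ of mesh $s/3$;
- a positive number $\eta_{j+1}\le\min(\eta_j/4,\,s/6)$.

We call $j$ a *channel*. Note that $\eta_j\le4^{-j}$ and $\sum_{i\ge j}\eta_i\le2\eta_j$. These choices have the following consequence.

**(Ch)** *If $(a_l)$ is $d_R$-Cauchy, $\|b_l\|\le2\eta_{j+1}$ and $g_j(a_lp_lb_l)$ is bounded, then $h_j(p_l)$ is bounded.*

Indeed, by (G1) we have $p_l\in a_l^{-1}qV_{2s/3}$, with $q$ ranging over a finite set. Each sequence $(a_l^{-1}q)$ is $d_L$-Cauchy. So $(p_l)$ is covered by finitely many left translates of $V_s$.

Apply Lemma 9 to $A_j$, $h_j$ and $p_0=1$. Call the resulting plays *$j$-plays*, and denote their tracks by $F_j(\pi)$.

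For $a\in G$ and $k\ge1$, define
$$\iota_k(a)=\min\Big\{j\ge k:\ \sup_{\|v\|\le4\eta_j}\|ava^{-1}\|<2^{-k-1}\Big\}.$$
This is nondecreasing in $k$ and upper semicontinuous in $a$. In particular, $\iota_k$ is bounded on a neighbourhood of each compact set.

### 5.2 States

A *state* $\sigma$ consists of a finite $j$-play $\pi^j$ for each $j$, all but finitely many equal to $(1)$, and of *reference points* $a_1,a_2,\dots\in G$. Let $w^j$ be the last term of $\pi^j$, and put
$$w=w^1w^2w^3\cdots,\qquad J_k=\max_{i\le k}\iota_i(a_i)\ge k.$$
In the initial state, all plays are $(1)$ and all reference points are $1$.

A *move of rank $k$* uses the channel $j=J_k$. It appends a point of $F_j(\pi^j)$ to $\pi^j$, which gives a new value of $w$. It then resets $a_i$ to this new value for every $i$ with $d_R(w,a_i)>2^{-i}$.

**Lemma 10.** *If every $w^j$ converges along an infinite sequence of moves, then $w$ converges.*

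*Proof.* Since $d_L(w,w^1\cdots w^j)\le2\eta_{j+1}$, the values of $w$ are $d_L$-Cauchy. To see that they are $d_R$-Cauchy, we show by induction that each $a_k$ is reset only finitely often.

Suppose $a_1,\dots,a_{k-1}$ are eventually constant. Then so is $J=J_{k-1}$, where $J_0=0$, and $P=w^1\cdots w^J$ converges. Suppose $a_k$ is reset at a late time $m$, so late that $d_R(P_{m'},P_m)\le2^{-k-1}$ for all $m'\ge m$.

Up to and including the next reset of $a_k$, every move uses a channel that is at most $J$ or at least $j=\iota_k(w_m)$. During this period,
$$w_{m'}=P_{m'}P_m^{-1}w_mv\quad\text{with }\|v\|\le4\eta_j .$$
Hence $d_R(w_{m'},w_m)\le2^{-k}$, and there is no next reset. ∎

### 5.3 Runs

A *run* is a nest $(U_m,y_m)$ together with states $\sigma_m$ and *targets* $T_j(m)\geq 0$. We write $w_m$ for the value of $w$ in $\sigma_m$, and put
$$z_m=y_mw_m^{-1}.$$
A run starts with the initial state and with all targets $0$. Each step $m\ge1$ is of one of the two kinds below and has a *predecessor* $m^-<m$. Targets not mentioned stay unchanged.

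**Steering step of rank $k$ and strength $t\ge0$.** The channel of the step is $j=J_k(\sigma_{m-1})$. Put $m^-=m-1$ and
$$T_j(m)=\max\{T_j(m-1),\ g_j(y_{m-1})-1\}+2^jt. \tag{1}$$
Let $P\subset U_{m-1}$ be any prescribed clopen neighbourhood of $y_{m-1}$.

If $g_j(y_{m-1})\ge T_j(m)+2^{-m}$, the step is *idle*: put $y_m=y_{m-1}$ and $\sigma_m=\sigma_{m-1}$. Otherwise the step is *active*: make a move of rank $k$ such that
$$y_m:=z_{m-1}w_m\in P\qquad\text{and}\qquad g_j(y_m)=T_j(m)+2^{-m}.$$

Such a move exists. The candidates for $y_m$ have the form $apb$ with $p\in F_j(\pi^j)$, where $a$ and $b$ are fixed and $\|b\|\le2\eta_{j+1}$. If none were suitable, then
$$\{p\in F_j(\pi^j):apb\in P,\ g_j(apb)<T_j(m)+2^{-m}\}$$
would be a nonempty relatively clopen subset of a track. By (Ch), $h_j$ would be bounded on it, which is impossible.

In either case, choose $U_m\subset P$ so that $(U_m,y_m)$ extends the nest and $g_j\ge g_j(y_m)-2^{-m}$ on $U_m$. Steering steps do not change $z$. For all $j$ and $m$ we have
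$$T_j(m)\le g_j\quad\text{on }U_m. \tag{2}$$

**Free step.** Here $(U_m,y_m)$ is any extension of the nest with $y_m\ne y_{m-1}$. Each free step will receive a *level*, which is a positive integer. Let $\mu_i(m)$ be the last free step up to time $m$ of level at most $i$, or $0$ if there is none. In particular $\mu_0(m)=0$. For $i\ge1$ put
$$D_i(m)=\sum_{k\ge i}d_R\big(z_{\mu_k(m)},z_{\mu_{k+1}(m)}\big),$$
a sum with finitely many nonzero terms. For a free step $m$ put
$$E_i(m)=D_i(m-1)+d_R(y_{m-1},y_m).$$

The level of $m$ is the least $\ell\ge1$ with $E_\ell(m)>\eta_\ell$. With $\mu=\mu_{\ell-1}(m-1)$, let $m^-$ be a time $l\in[\mu,m-1]$ that minimizes $d_R(z_\mu,y_mw_l^{-1})$. Put $\sigma_m=\sigma_{m^-}$. By the right invariance of $d_R$,
$$d_R(z_\mu,z_m)\le d_R(z_\mu,z_l)+d_R(y_l,y_m)\qquad(\mu\le l<m). \tag{3}$$

After this step, $D_i(m)=0$ for $i\ge\ell$. For $i<\ell$, inequality (3) with $l=m-1$ gives $D_i(m)\le E_i(m)\le\eta_i$. Thus, at all times,
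$$d_R(z_{\mu_i(m)},z_m)\le D_i(m)\le\eta_i . \tag{4}$$
In particular, if there are only finitely many free steps of each level, then $(z_m)$ is $d_R$-Cauchy.

### 5.4 Charges

An *$i$-epoch* is a maximal interval of steps $m$ on which $\mu_i(m-1)$ is constant. If it ends, its last step is a free step of level at most $i$. The epoch is *full* if that level is exactly $i$.

For a free step $m$, let $R$ be the largest earlier value of $E_i$ in the same $i$-epoch, or $0$ if there is none. Define the *charge*
$$c_i(m)=(E_i(m)-R)^+.$$
We use three facts.

- **(C1)** The charges $c_i$ in a full $i$-epoch add up to more than $\eta_i$.
- **(C2)** $d_R(y_{m-1},y_m)\le\eta_i+c_i(m)$ for every free step $m$.
- **(C3)** If no full $i$-epoch with $i\le I$ lies entirely after time $N$, then at most $I$ free steps after $N$ have level at most $I$.

The first is immediate, and the second holds because $R\le\eta_i$. For the third, let $m<m'$ be consecutive such steps, with levels $\ell$ and $\ell'$. If $\ell\le\ell'$, then $(m,m']$ is a full $\ell'$-epoch. So the levels strictly decrease.

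Finally, put
$$I_k(m)=\max_{l<m}\iota_k(z_l^{-1})\ge k.$$

### 5.5 The tree

Each node carries a finite run. Let a node of depth $n-1$ have last term $(U,y)$ at time $m-1$. List the vectors of $\mathbb Q_{\ge0}^n$, each infinitely often.

For the $r$-th vector $\lambda$, form a *steered child* with label $\lambda$ by performing $n+1$ steering steps:

1. an *opening step* of rank $n$ and strength $1$;
2. for $k=1,\dots,n$, a step of rank $k$ and strength $\lambda(1)+\dots+\lambda(k)$.

Perform the opening step inside an $r$-fine clopen neighbourhood of $y$ that misses the last sets of the earlier steered children.

All these opening steps use the same channel $j$. By (1) and (2), $g_j\ge g_j(y)+1$ on the last set of every steered child. So these sets miss $y$, and by (LF) their union is clopen.

Partition the rest of $U$ into finitely many nonempty $m$-fine clopen sets. In each, choose a point other than $y$ that minimizes $g$ to within $2^{-m}$. This is possible because $G$ has no isolated points. Each choice defines a free step $m$, and hence a *free child*. Give it the label
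$$\lambda(k)=\sum_{i\le I_k(m)}\frac{c_i(m)}{\eta_i}\qquad(k\le n). \tag{5}$$

This defines a labelled tree of nests $\mathcal T$ of width $\omega$.

## 6. Proof of Proposition 7: verification

### 6.1 Three properties of infinite runs

**Lemma 11.** *Let $N\ge1$. Suppose that the sum $\tau$ of the numbers $2^jt$, over the steering steps in channel $j$ after $N$, is at most $1/2$. Then every active step $m>N$ in channel $j$ satisfies*
$$g_j(y_m)\le T_j(N)+\tau+2^{-m}.$$

*Proof.* Otherwise $T_j(m)>T_j(N)+\tau$. So the maximum in (1) was attained by its second entry at some step $l\in(N,m]$ in channel $j$. For the last such $l$,
$$T_j(m)\le g_j(y_{l-1})-1+\tau .$$
We also have $g_j(y_{m-1})\ge g_j(y_{l-1})-2^{-l}$. This is trivial if $l=m$, and otherwise follows from $y_{m-1}\in U_l$. Hence
$$g_j(y_{m-1})\ge T_j(m)+\tfrac12-2^{-l}\ge T_j(m)+2^{-m}.$$
So step $m$ is idle, a contradiction. ∎

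**Lemma 12.** *Suppose that $(z_m)$ is $d_R$-Cauchy and that, for each $j$, $g_j(y_m)$ is bounded over the active steps in channel $j$. Then $(w_m)$ has a convergent subsequence.*

*Proof.* The map $m\mapsto m^-$ makes the set of times a rooted tree. If some $l$ has infinitely many children, then $w_m=w_l$ infinitely often, and we are done. Otherwise König's lemma gives an infinite path. Along it, each state equals the previous one or arises from it by a move.

We show by induction that each $w^j_m$ converges along the path. This is clear if the path has only finitely many active steps in channel $j$. Otherwise, at those steps,
$$y_m=(z_mw_m^1\cdots w_m^{j-1})\,w_m^j\,b_m,\qquad\|b_m\|\le2\eta_{j+1},$$
and the first factor is $d_R$-Cauchy. By (Ch), $h_j$ is bounded on the resulting infinite $j$-play. That play converges by Lemma 9. Now apply Lemma 10. ∎

Put $\psi(\delta)=2\delta+\sum_k\min(\eta_k,\delta)$. Then $\psi(\delta)\to0$ as $\delta\to0$.

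**Lemma 13.** *Suppose that $\{y_m:m\ge N\}$ has $d_R$-diameter at most $\delta$, and that $\psi(\delta)\le\eta_I$. Then at most $I$ free steps after $N$ have level at most $I$, and*
$$\sum_{m>N}c_i(m)\le(I+1)\psi(\delta)\qquad(i\le I).$$

*Proof.* Let $m\ge N$ and suppose $\mu_i(m)\le N$. Write $\mu_k=\mu_k(m)$ and consider the $k$-th term of $D_i(m)$. If $\mu_k<\mu_{k+1}$, then step $\mu_{k+1}$ has level $k+1$, so (3) applies to it with $\mu=\mu_k$. There are three cases.

- If $\mu_{k+1}\le N$, the term is the same as in $D_i(N)$.
- If $\mu_k\le N<\mu_{k+1}$, the term is at most $D_k(N)+\delta$, by (3) with $l=N$.
- If $N<\mu_k$, the term is at most $\min(\eta_k,\delta)$, by (4) and by (3) with $l=\mu_k$.

Therefore $D_i(m)\le D_i(N)+\psi(\delta)-\delta$. So in the $i$-epoch containing step $N+1$, all values of $E_i$ after $N$ are at most $D_i(N)+\psi(\delta)$. Also, $D_i(N)$ is either $0$ or at most a value of $E_i$ attained in this epoch by time $N$. Hence this epoch contributes at most $\psi(\delta)$ to the charges after $N$.

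The same argument applies with any later time in place of $N$. So every $i$-epoch lying after $N$ has total charge at most $\psi(\delta)$. For $i\le I$, such an epoch is not full, by (C1). Now (C3) gives the first assertion. It follows that at most $I+1$ of the $i$-epochs contribute to the sum, which gives the second. ∎

### 6.2 Convergent branches are summable

In the remaining lemmas, $b$ is a fixed branch, $b|n$ is its node of depth $n$, and $N=N(n)$ is the time at which the run of $b|n$ ends. Primes refer to a second branch $b'$.

**Lemma 14.** *Let $b$ converge to $x$. For all $i$ and $\varepsilon>0$ there are $n_0$ and $\delta>0$ with the following property. If $n\ge n_0$, $b'|n=b|n$, and $\rho(y_m',x)\le\delta/2$ for all $m\ge N$, then $S_i^n(b')<\varepsilon$. In particular, $b$ is summable.*

*Proof.* By Lemma 13 and (4), $(z_m)$ is $d_R$-Cauchy. By Lemma 12, the sequence $z_m=y_mw_m^{-1}$ has a convergent subsequence. So $(z_m)$ converges, and hence $(w_m)$ converges too. The closures $Y$ of $\{y_m\}$ and $W$ of $\{w_m\}$ are therefore compact. So is $Z=YW^{-1}$, which contains every $z_m$.

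*The points $z_m'$ stay near $Z$.* Let $b'$ be as in the statement, and suppose $\psi(\delta)\le\eta_I$. By Lemma 13, the times from $N$ onwards split into at most $I+1$ intervals on which $\mu'_I$ is constant. By (4), $z'$ varies by at most $2\eta_I$ on each of them.

At a free step $m>N$ we have $z'_m=y'_m(w'_{m^-})^{-1}$. If $m^-\le N$, this point is within $\delta$ of $Z$ in the metric $d_R$. Otherwise it is within $\delta$ of $z'_{m^-}$. Consequently,
$$d_R(z_m',Z)\le(I+1)(2\eta_I+\delta)\quad\text{for all }m.$$
Choosing first $I$ and then $\delta$, we can make this bound as small as we wish. So all the points $(z'_m)^{-1}$ and $w'_m=(z'_m)^{-1}y'_m$ can be confined to any given neighbourhood of the compact set $Z^{-1}\cup Z^{-1}Y$.

Fix $k\ge i$ with $2^{2-k}<\varepsilon/2$, and put $n_0=k$. Reference points are earlier values of $w'$, and $\iota_k$ is bounded near compact sets. Hence there is $L$ such that, for all sufficiently small $\delta$ and all $b'$ as in the statement,
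$$I_k'(m)\le L\quad\text{and}\quad J_k(\sigma_m')\le L\qquad\text{for all }m.$$

*Free nodes.* By (5) and Lemma 13, for small $\delta$ these contribute at most $L(L+1)\psi(\delta)/\eta_L<\varepsilon/2$ to $S_i^n(b')$.

*Steered nodes.* Take $\delta$ so small that $|g_j(y_m')-g_j(x)|\le1/2$ for $j\le L$ and $m\ge N$. By (1) and (2), the numbers $2^jt$ of the steps after $N$ in a channel $j\le L$ then add up to at most $2$. Steps of rank $k$ use channels in $[k,L]$. So their total strength after $N$ is at most
$$\sum_{j\ge k}2^{1-j}=2^{2-k}<\varepsilon/2.$$
Each steered node of depth greater than $n$ contains a step of rank $k$ whose strength is at least $\lambda(i)$. Thus $S_i^n(b')<\varepsilon$.

Taking $b'=b$ and $n$ large shows that $b$ is summable. ∎

### 6.3 Summable branches are convergent

Let $n\ge j$. After depth $n$, opening steps do not use channel $j$, and the other steps in that channel have rank at most $j$. So, on any branch, the number $\tau$ of Lemma 11 for channel $j$ and time $N(n)$ satisfies
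$$\tau\le j2^j(S_1^n+\dots+S_j^n). \tag{6}$$
By (5), we also have
$$\sum_{m>N(n)}c_j(m)\le\eta_jS_j^n. \tag{7}$$

**Lemma 15.** *Every summable branch is convergent.*

*Proof.* Each free step of level $i$ ends a full $i$-epoch. By (7) and (C1), there are only finitely many such steps. So $(z_m)$ is $d_R$-Cauchy.

We show that $(z_m)$ is also $d_L$-Cauchy. We may assume that there are infinitely many free steps. Fix $k$. The levels tend to infinity, so there are arbitrarily late free steps whose level is smaller than that of every later free step. Choose such a step $m$, of level $\ell$, at a depth $n\ge k$ with $S_k^n<1$. Put $I=\iota_k(z_m^{-1})$.

No later free step has level at most $I$. Otherwise let $m'$ be the first one, with level $i$. Then $(m,m']$ is a full $i$-epoch, throughout which $I_k\ge I\ge i$. By (5) and (C1), $S_k^n>1$, a contradiction.

Now apply (4) with index $\max(I,\ell)$. For every $m'\ge m$ we get $z_{m'}=vz_m$ with $\|v\|\le\eta_I$. Therefore
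$$d_L(z_m,z_{m'})=\|z_m^{-1}vz_m\|<2^{-k}.$$

Thus $(z_m)$ converges. By (6) and Lemma 11, the hypotheses of Lemma 12 hold. So $y_m=z_mw_m$ has a cluster point, and Lemma 4(a) applies. ∎

**Lemma 16.** *Let $b$ converge to $x$, and let $\varepsilon>0$. There are $I$, $n_0$ and $\delta>0$ with the following property. If $n\ge n_0$, $b'|n=b|n$, and $S_k^n(b')<\delta$ for all $k\le I$, then $\rho(y_m',x)<\varepsilon$ for all $m\ge N$.*

*Proof.* Let $Y=\{x\}\cup\{y_m:m\ge0\}$. This set is compact, and $\bigcap U_m=\{x\}$. So for some $N_1$, the set $Y$ lies in the open set
$$\Omega=\{y:\rho(y,x)<\varepsilon\}\cup(G\setminus U_{N_1}).$$
Choose $\gamma>0$ with $V_\gamma YV_{2\gamma}\subset\Omega$, and then $I$ with $4(I+1)\eta_I\le\gamma$. If $n_0\geq\max(I,N_1)$ is large and $\delta<1$ is small, the run of every $b'$ as in the statement has two properties.

1. Every active step $m>N$ in a channel $j\le I$ has $y'_m\in xV_\gamma$. This follows from (6), Lemma 11 and (G3), since $x,y_m'\in U_N$ and $T_j(N)\le g_j(x)$ by (2).
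2. At most $I$ free steps after $N$ have level at most $I$. Call these steps *major*. Each major step $m$ has $d_R(y_{m-1}',y_m')\le2\eta_I$. This follows from (7) and (C1)–(C3).

Call a time $l$ *good* if $l\le N$ or if $l$ is an active step in a channel at most $I$. For good $l$ we have $y_l'\in YV_\gamma$.

Given $m$, follow the predecessors $m,m^-,m^{--},\dots$ until the first time $l$ that is good or major. Each step passed is idle, or active in a channel greater than $I$, or free of level greater than $I$. Passing from such a step to its predecessor changes neither $\mu_I'$ nor the plays in channels $1,\dots,I$. Hence, by (4),
$$y_m'=z_m'(z_l')^{-1}\cdot y_l'\cdot(w_l')^{-1}w_m'\ \in\ V_{2\eta_I}\,y_l'\,V_{4\eta_{I+1}}.$$
If $l$ is major, then $y_l'\in V_{2\eta_I}y_{l-1}'$, and we repeat the argument from $l-1$.

After at most $I+1$ rounds we reach a good time. So $y_m'\in V_\gamma YV_{2\gamma}\subset\Omega$. For $m\ge N$ we also have $y_m'\in U_{N_1}$, and hence $\rho(y_m',x)<\varepsilon$. ∎

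*Proof of Proposition 7.* By Lemmas 4(a), 14 and 15, taking limits is a bijection $\Sigma(\mathcal T)\to G$. It is continuous by Lemma 16. Its inverse is continuous by Lemmas 4(b) and 14. By Lemma 5, $G\approx\mathbb M^\omega$. ∎

This completes the proof of Theorem A.

## 7. Applications

### Proof of Corollary B

As recalled in the introduction, the homeomorphism groups of the carpet and of $\mu^n$ are AZD [OT], have positive dimension [D1], and are not homeomorphic to $\mathfrak E_c$ [DMS]. So Theorem A applies.

For the Lelek fan $L$, put $\varphi(c)=\exp(-\sum_{i\in c}1/i)$ for $c\in2^{\mathbb N}$. Represent $L$ as $\{(c,t):0\le t\le\varphi(c)\}$ with the set $t=0$ collapsed to a point. The endpoints $(c,\varphi(c))$, for $c\in\mathcal I$, are dense and form a topological copy of $\mathcal I$. Every homeomorphism of $L$ permutes them.

Let $B_n$ be the set of homeomorphisms $f$ such that, for all $c\in\mathcal I$:

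- $\varphi(f(c))$ and $\varphi(f^{-1}(c))$ are at least $\varphi(c)-1/n$;
- if $\varphi(c)\ge1/n$, then $f(c)\cap[1,n]=c\cap[1,n]$.

Each condition defines the preimage of a closed subset of $2^{\mathbb N}$ under a continuous map, so $B_n$ is a C-set. The first condition, taken over all $c$, says that $f$ changes the height of each endpoint by at most $1/n$. Since the endpoints are dense, the sets $B_n$ form a neighbourhood base at the identity. So the group is AZD.

Fix $n$. For $a\in\mathcal I$ disjoint from $[1,n]$, define
$$f_a(c,t)=\Big(c\triangle a,\ t\exp\Big(\sum_{i\in a\cap c}\tfrac1i-\sum_{i\in a\setminus c}\tfrac1i\Big)\Big)\quad\text{if }c\supset[1,n],$$
and let $f_a$ be the identity elsewhere. The map $a\mapsto f_a$ is a continuous homomorphism on an open subgroup of $\mathcal I$. It is an embedding, because $f_a$ sends the endpoint $[1,n]$ to $[1,n]\cup a$. Its image has positive dimension and moves only points of height at most $\varphi([1,n])$, which tends to $0$. So Theorem A(2) applies. ∎

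### Proof of Corollary C

By Solecki's theorem [S], such an ideal is a Polish group under a metric $\phi(a\triangle b)$, where $\phi$ is a lower semicontinuous submeasure on $\mathbb N$. This topology is finer than the topology inherited from $2^{\mathbb N}$, and its closed balls are relatively closed in the latter. So the group is AZD, and Theorem A applies. ∎

### Proof of Theorem D

Since $\mathbb M\approx\mathfrak E_c$, it suffices to show that $\mathcal K(\mathbb M)\approx\mathbb M^\omega$.

The nonempty compact sets $C\subset\Lambda^{\mathbb N}$ are the branches of the tree whose nodes of depth $n$ are the nonempty finite subsets of $\Lambda^n$, ordered by projection. Put
$$f_N(C)=\sup_{x\in C}\sum_{n>N}|x_n|.$$
The topology of $\mathbb M$ is given by the metric $\sum_{x_n\ne x_n'}(2^{-n}+|x_n|+|x_n'|)$. Together with Dini's theorem, this gives two facts.

- $C\in\mathcal K(\mathbb M)$ if and only if $f_N(C)\to0$.
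- $C^l\to C$ in $\mathcal K(\mathbb M)$ if and only if the branches agree on longer and longer initial segments and $\lim_N\limsup_lf_N(C^l)=0$.

We label the tree so that these become the conditions defining $\Sigma(\mathcal T)$. Each node $s$ carries marked strings $u_0,u_1,u_2,\dots\in s$, not necessarily distinct.

*Special children.* Let $s$ have depth $n-1$. List $\mathbb Q_{\ge0}^n$ with infinite repetitions. For the $r$-th vector $\lambda$, put $t_k=2^{-k}\min(\lambda(k),1)$. Give the label $\lambda$ to the child
$$\{u^\frown(0,1):u\in s\}\ \cup\ \{u_k{}^\frown(t_k,k+1):1\le k\le n\}\ \cup\ \{u_0{}^\frown(0,n+1+r)\}.$$
Move the mark $u_0$ to $u_0{}^\frown(0,1)$, and move $u_k$ to $u_k{}^\frown(t_k,k+1)$ for $1\le k\le n$. The marks with $k>n$ stay with $u_0$. When the weights $t_k$ collected during the current *excursion* of $u_k$ reach a total of at least $2^{-k}$, that excursion ends and $u_k$ is returned to $u_0$.

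*Ordinary children.* All other children are ordinary. For these, choose one extension of each string of $s$ and move the marks accordingly.

Along a branch $C$, let $F(p,q)$ be the supremum, over $x\in C$, of the weight of $x$ at the ordinary depths in $(p,q]$. Put
$$\beta_k(q)=\sum_{p\ge0}(F(p,q)-2^{-k})^+.$$
This number is determined by the node of depth $q$. Give an ordinary node of depth $q$ the label $\lambda(k)=\beta_k(q)-\beta_k(q-1)$ for $k\le q$.

*Estimates.* Write $S_k^N=A_k^N+B_k^N$ for the contributions of the special and ordinary nodes. Define $f_N^{\rm sp}$ and $f_N^{\rm or}$ like $f_N$, counting only special or only ordinary depths. Then
$$\max(f_N^{\rm sp},f_N^{\rm or})\le f_N\le f_N^{\rm sp}+f_N^{\rm or}.$$

Different excursions leave the path of $u_0$ at different depths or through different letters. So the special weight of any $x\in C$ comes from a single excursion. An excursion of $u_k$ has weight at most $2^{1-k}$. After depth $N$, the mark $u_k$ either makes an entire excursion or takes part in at most two. Hence
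$$2^{-k-1}\min(1,A_k^N)\ \le\ f_N^{\rm sp}\ \le\ \sup_j2^{-j}\min(2,A_j^N).$$

For $N\ge k$ we have $B_k^N=\beta_k(\infty)-\beta_k(N)$. The term $p=N$ gives
$$f_N^{\rm or}\le2^{-k}+B_k^N.$$
If $f_P^{\rm or}\le2^{-k}$, then only the terms with $p<P$ are nonzero, and so
$$B_k^N\le Pf_N^{\rm or}.$$

These inequalities show that $f_N(C)\to0$ exactly when $C$ is summable. They also show that $\lim_N\limsup_lf_N(C^l)=0$ exactly when $\lim_N\limsup_lS_k^N(C^l)=0$ for every $k$. Thus $\mathcal K(\mathbb M)\approx\Sigma(\mathcal T)\approx\mathbb M^\omega$, by Lemma 5. ∎
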